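\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
\newtheorem*{out}{Outline}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\A}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{The embedding conjecture in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
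\begin{abstract}
Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. We show that for fixed $q$ and all sufficiently large $n$, every closed smooth $n$-manifold embeds in $\R^{2n-q}$ if and only if $\alpha(n)>q$. Thus, for each value of $\alpha(n)$, the conjectured embedding dimension $2n-\alpha(n)+1$ is correct for all but finitely many $n$.
\end{abstract}
\maketitle

\section{Introduction}

Whitney showed that a closed smooth $n$-manifold embeds in $\R^{2n}$. For most $n$ this is not the smallest Euclidean space that will do. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$. The product of the projective spaces $\R P^{2^j}$, taken over the binary digits $2^j$ of $n$, has $\bar w_{n-\alpha(n)}\neq 0$, so it does not embed in $\R^{2n-\alpha(n)}$. Massey \cite{Massey} proved that Stiefel--Whitney classes never give a better lower bound. The \emph{embedding conjecture} asserts that every closed smooth $n$-manifold embeds in
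$$
\R^{2n-\alpha(n)+1}
$$
(see \cite[\S2]{Skopenkov}).

Forty years have passed since R.~Cohen \cite{Cohen} proved the corresponding statement for immersions in $\R^{2n-\alpha(n)}$. The embedding conjecture holds up to cobordism, by a theorem of R.~L.~W.~Brown \cite{Brown}. For the manifolds themselves, the traditional approach has been to fix a small number $q$ and to ask for which $n$ all $n$-manifolds embed in $\R^{2n-q}$. Our main result answers this question for every $q$, apart from finitely many $n$.

\begin{bigthm}\label{main}
For each $q\ge 0$ there is an integer $n_0(q)$ such that, for $n\ge n_0(q)$, the following are equivalent:
\begin{itemize}
\item every closed smooth $n$-manifold embeds smoothly in $\R^{2n-q}$;
\item $\alpha(n)>q$.
\end{itemize}
In particular, for each $a\geq 1$ the embedding conjecture holds in all but finitely many of the dimensions $n$ with $\alpha(n)=a$.
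\end{bigthm}

{\flushleft \it Remarks:}

{\flushleft (1).} The case $q=0$ is Whitney's theorem, and $q=1$ is due to Haefliger and Hirsch \cite{HH}, combined with \cite{Massey}. Already for $q=2$, the published results known to me carry extra hypotheses \cite{Bausum}, \cite{Thomas}. For instance, Bausum's work gives an embedding in $\R^{2n-2}$ when $\alpha(n)\ge5$, under an orientability condition depending on $n$ mod $4$ (see \cite[Th.\ 2.3]{Skopenkov}).
\medskip

{\flushleft (2).} Theorem \ref{main} falls short of the full conjecture, which says that there are no exceptional dimensions at all. The proof is by compactness and gives no estimate for $n_0(q)$.
\medskip

{\flushleft (3).} We use Cohen's theorem. It is applied to an auxiliary manifold of bounded dimension, and not to the manifold being embedded.
\medskip

The starting point is an idea from Klein's work on Poincar\'e diagonals \cite{Klein}: the double points of a map can be replaced by the stable Hopf invariant of a collapse map, in the form given by Crabb and Ranicki \cite{CR}, and the dependence on an unstable normal bundle can be removed by dividing out the contribution of the diagonal. Such an invariant needs no transversality. Klein used this to treat Poincar\'e spaces. We use it to pass to the limit of a sequence of hypothetical counterexamples $M_i$ whose dimensions $n_i$ tend to infinity.

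The limit is a $2$-profinite space $\hat B$, and the $n_i$ converge $2$-adically to some number $c$. By James periodicity, the Hopf invariants converge to a class in a Tate spectrum. A form of the Segal conjecture shows that $c$ is a non-negative integer, and converts this class into a bordism class $\zeta$ of $c$-manifolds in $\Map(\R P^\infty,\hat B)$. Cohen's theorem, applied to $\zeta$, accounts for the binary digits of $c$.

The main difficulty is to account for the digits of $n_i-c$, which disappear in the limit. Suppose that there are at least $w$ of them. We replace the smash square in the Hopf invariant by the smash power indexed on $V=(\Z/2)^w$. The non-vanishing of a power sum over $V$ then shows that $\zeta$ is a $w$-fold finite difference, and each difference saves one dimension.

The combination of $2$-adic James periodicity with Lin's theorem is familiar from the theory of the root invariant \cite{MR}. The form of the Segal conjecture that we need is derived from work of Adams, Gunawardena and Miller \cite{AGM} and of Lannes \cite{Lannes}, in the spirit of Lannes and Zarati \cite{LZ}. Related recent statements appear in \cite{BS} and \cite{Nikolaus}. The fact about power sums goes back to Carlitz.

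\begin{out}
\S2 fixes notation and quotes Cohen's theorem. In \S3 we describe the embedding obstruction. \S4 computes the Tate spectra that occur. In \S5 we take the limit of a sequence of manifolds. \S6 exhibits $\zeta$ as a finite difference, and \S7 shows how finite differences save dimensions. Theorem \ref{main} is proved in \S8.
\end{out}

\section{Preliminaries}

\subsection*{Spaces and spectra}
Cohomology has coefficients in $\F$ unless otherwise stated. We write $\A$ for the Steenrod algebra, $H$ for the mod $2$ Eilenberg--Mac\,Lane spectrum, $S$ for the sphere spectrum, $\Z_2$ for the $2$-adic integers, and $X_{\le D}$ for a Postnikov section. A spectrum is \emph{$2$-finite} if the sum of its homotopy groups is a finite $2$-group. A space is $2$-finite if it has finitely many components, each having finitely many non-zero homotopy groups, all of them finite $2$-groups.

Let $C$ be the group of order two, $\sigma$ its sign representation and $\rho=1+\sigma$. Let $V$ be an elementary abelian $2$-group of rank $w\ge1$, with regular representation $\rho_V=\bigoplus_{\chi\in V^*}\chi=1+\bar\rho_V$. All actions are Borel actions, that is, functors on $BV$. Thus, if $W$ and $B$ have trivial actions, an equivariant map $W\to B$ is the same as a map $W\to B^{hV}=\Map(BV,B)$. It is not determined by its underlying map. For a spectrum $T$, let $N^VT$ be the smash power indexed on $V$. For $C\subset V$ and a $C$-spectrum $X$, let $N_C^VX$ be the smash power indexed on $V/C$.

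\subsection*{Tate constructions}
For a $V$-spectrum $X$, put
$$
X^{\tau V}=\colim_k\,(X\wedge S^{k\bar\rho_V})^{hV},\qquad
t_VX=\holim_k\,\big((X\wedge S^{-k\bar\rho_V})_{hV}\big)^\wedge_2 .
$$
Both functors are exact and vanish on spectra induced from proper subgroups. A class in $\pi_nX^{\tau V}$ is represented by a $V$-map $S^{n-U}\to X$, where $U$ is a representation with $U^V=0$. It therefore induces a map $\Sigma^nt_VX'\to t_V(X\wedge X')$, which we write as multiplication. We abbreviate $X^{\tau C}$ to $X^t$. This is the usual Tate spectrum, and $X^t\simeq\Sigma t_CX$ when $X$ is bounded below \cite{GM}.

Let $C\subset V$ and $n\ge0$, and let $\xi\in\pi_nX^t$ be represented by $S^{n-k\sigma}\to X$. Applying $N_C^V$ and restricting along $S^n\subset S^{n\Ind 1}$ gives the \emph{norm}
$$
N_C^V\xi\in\pi_n(N_C^VX)^{\tau V}.
$$
It is multiplicative, up to signs depending only on degrees. Such signs will never matter.

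\subsection*{Limits}
Fix a non-principal ultrafilter $\mathfrak u$ on the natural numbers. ``Almost all'' and ``$\lim_i$'' refer to $\mathfrak u$. If $X$ is connective and of finite type, then $\pi_dt_VX$ is a profinite group. It is the inverse limit of the groups $\pi_dt_V(X_{\le D})$, because $\pi_d$ of each term of the tower depends only on a Postnikov section of $X$. Hence a sequence
$$
\xi_i\in\pi_dt_V(X_{\le D_i}),\qquad \lim\nolimits_i D_i=\infty,
$$
has a limit in $\pi_dt_VX$. When $V=C$ the groups $\pi_*(X_{\le D})^t$ are finite, so in each of them the limit agrees with $\xi_i$ for almost all $i$.

\subsection*{Periodicity}
We have $\widetilde{KO}(BC)=\Z_2\cdot(\sigma-1)$, so there is a $C$-spectrum $S^{\kappa(\sigma-1)}$ for every $\kappa\in\Z_2$. Given $D$, the bundle $\kappa(\sigma-1)$ is trivial over $\R P^{D+1}$ as soon as $\kappa$ is sufficiently divisible by $2$. There is then a $C$-map $S^{\kappa(1-\sigma)}\to S_{\le D}$ of degree one. For an integer $\kappa=m$ it defines a unit
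$$
\beta^m\in\pi_m(S_{\le D})^t ,
$$
whose image in $\pi_*H^t=\F[t^{\pm1}]$ is $t^{-m}$.

\subsection*{Thom spectra}
A \emph{pair} $(X,E)$ is a space with a local system of connective spectra. Its Thom spectrum $X^E$ is the colimit of $E$. A virtual bundle $\nu$ of rank zero is regarded as the local system $S^\nu$. The pair is \emph{finite} if $X$ and the fibers of $E$ are $2$-finite. If $V$ acts on $X$ (no action on $E$ is assumed), we get a $V$-spectrum
$$
\Th_V(X)=\Th_V(X,E)=\colim_X\ \bigwedge_{g\in V}g^*E .
$$
We write $\Th$ for $\Th_C$. Suppose that the action on $X$ is trivial. Then $\Th_V(X,\nu)=X^{\nu\otimes\rho_V}$. Pulling $E$ back along evaluation at the identity, we also have
$$
\Th_V(\Map(V,X))=N^V(X^E),\qquad \Th_V(\Map(V/C,X))=N_C^V\Th(X).
$$
If $X$ is a finite complex, the diagonal $X\to\Map(V,X)$ induces an equivalence on $\Th_V(-)^{\tau V}$, since the cofiber is built from finitely many induced spectra. The Tate diagonal $X^E\to N^V(X^E)^{\tau V}$ therefore lifts to a natural map
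$$
\eps_V\colon X^E\to\Th_V(X)^{\tau V}.
$$
We extend it to all $X$ by taking colimits, and write $\eps=\eps_C$. For a general $V$-space $X$, the equivariant map $X^{hV}\to X$ then gives a map $(X^{hV})^E\to\Th_V(X)^{\tau V}$, which we also call $\eps_V$.

\begin{lem}\label{eps}
Let $X$ have trivial action, and let $\zeta\in\pi_nX^E$.
\begin{enumerate}
\item The diagonal $X\to\Map(V/C,X)$ takes $\eps_V(\zeta)$ to $\pm N_C^V\eps(\zeta)$.
\item If $E=\nu$ and $\iota$ is a $V$-automorphism of $\nu\otimes\rho_V$, then $\iota\,\eps_V(\zeta)=\eps_V(\iota^V\zeta)$, where $\iota^V$ is the restriction of $\iota$ to the fixed subbundle $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $X$ is a finite complex. In (1), both classes map to the class of $N^V\zeta$ under an equivalence. In (2), $X^{\nu\otimes\rho_V}$ is a genuine $V$-spectrum with geometric fixed points $X^\nu$, and $\eps_V$ is the natural map from these to the Tate construction.
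\end{proof}

\subsection*{Immersions}
For a closed $n$-manifold $M$, let $\nu=n-TM$ and let
$$
x_M\colon S^n\to M^\nu
$$
be the stable Pontryagin--Thom collapse.

We use the immersion theorem in its original form. Brown and Peterson \cite{BP1}, \cite{BP2} construct a space $BO/I_c\to BO$ to which the normal bundle of every closed $c$-manifold lifts. The cohomology of its Thom spectrum is a sum of Brown--Gitler modules
$$
\Sigma^j\A/\A\{\chi(Sq^l):2l>c-j\},\qquad j\le c ,
$$
where $\chi$ here denotes conjugation. Cohen \cite{Cohen} proves that $BO/I_c\to BO$ lifts to $BO(c-\alpha(c))$.

\begin{prop}\label{cohen}
Let $Z$ be a closed $c$-manifold and $k=c-\alpha(c)$. Then $\eps(x_Z)$ is represented by a $C$-map
$$
f_Z\colon S^{c-k\sigma}\to\Th(Z).
$$
If $\alpha(c)\ge2$, we can arrange that the underlying class of $f_Z$ is killed, $2$-locally, by a power of $2$ depending only on $c$.
\end{prop}

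\begin{proof}
Let $\nu'$ be the normal bundle of rank $k$ pulled back from $BO/I_c$ (for $c\le1$ it is zero). Define $f_Z$ by desuspending the composite $S^{c+k}\to Z^{\nu'}\subset Z^{\nu'\otimes\rho}$ by $k\rho$. The Hurewicz image of its underlying class is Poincar\'e dual to the twisted Euler class of $\nu'$.

The Brown--Gitler modules with $j\le c-2$ are $Sq^1$-acyclic. So if $k\le c-2$, the cohomology of the Thom spectrum of $BO/I_c$ with $\Z_2$ coefficients is killed by $2$ in degree $k$. The Euler class comes from this group. Finally, the kernel of the Hurewicz map of a connective spectrum has exponent bounded in terms of the degree.
\end{proof}

\section{The Hopf invariant of the collapse}

Let $M$ be a closed $n$-manifold. Define $Y(M)$ by the cofiber sequence of connective $C$-spectra
$$
\Th(M)\xrightarrow{\ \Delta\ }\Th(M\times M)=M^\nu\wedge M^\nu\longrightarrow Y(M).
$$
It is built from finitely many free cells, so its homotopy orbits and homotopy fixed points agree. For $k\ge0$, the composite
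$$
S^{n-k\sigma}\longrightarrow S^{n\rho}\xrightarrow{\,x_M\wedge x_M\,}M^\nu\wedge M^\nu\longrightarrow Y(M)
$$
thus defines a class
$$
o_k(M)\in\pi_n\big(Y(M)\wedge S^{k\sigma}\big)_{hC}.
$$
If $M$ has a normal bundle $\nu'$ of rank $k$, the stable Hopf invariant of the collapse $x\colon S^{n+k}\to M^{\nu'}$ is the difference $(x\wedge x)\Delta-\Delta x$ (see \cite{CR}, \cite[\S5]{Klein}). Its image modulo the diagonal is $o_k(M)$. The choice of $\nu'$ has disappeared, as it does for the obstruction of \cite{Klein}.

\begin{prop}\label{haefliger}
The order of $o_k(M)$ is a power of $2$. If $2k\ge n+3$ and $o_k(M)=0$, then $M$ embeds in $\R^{n+k}$.
\end{prop}

\begin{proof}
Let $W\subset M\times M$ be the complement of an invariant open tubular neighborhood of the diagonal. Atiyah duality identifies $Y(M)=\Sigma^{n\rho}(W/\partial W)^{-TW}$ with the $n\rho$-fold suspension of the dual of $W_+$, and takes $x_M\wedge x_M$ to the unit. So $o_k(M)$ is the stable cohomotopy Euler class of $(n+k)\sigma$ over $W/C$. It vanishes on the double cover $W$, which gives the first claim.

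Since $k\ge2$, we have $\dim W<2(n+k-1)$. In this range the vanishing of the Euler class gives a nowhere zero section \cite[\S2]{Crabb}, that is, an equivariant map $W\to S^{n+k-1}$. By Haefliger's theorem \cite{Haefliger}, such a map yields a smooth embedding when $2(n+k)\ge3(n+1)$.
\end{proof}

The classes $o_k$ can be assembled into a single one. Write $Y=Y(M)$ and let $D<n$. The spectrum $(Y_{\le D})^{hC}$ has no homotopy above degree $D$, so the boundary map
$$
\pi_{n+1}(Y_{\le D})^t\to\pi_n(Y_{\le D})_{hC}
$$
is an isomorphism. Let
$$
\ell(M)\in\pi_{n+1}(Y_{\le D})^t
$$
correspond to $o_0(M)$. Smashing with $S^{k\sigma}$ does not change the Tate spectrum. For $q\le D$ and $k=n-q$, the boundary of $\ell(M)$ in
$\pi_n(Y_{\le D}\wedge S^{k\sigma})_{hC}=\pi_n(Y\wedge S^{k\sigma})_{hC}$
is $o_k(M)$.

\begin{lem}\label{boundary}
The connecting map $\partial\colon Y\to\Sigma\Th(M)$ takes $\ell(M)$ to $\pm\eps(x_M)$ in $\pi_n(\Th(M)_{\le D-1})^t$.
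\end{lem}

\begin{proof}
Apply the cofiber sequence $(-)_{hC}\to(-)^{hC}\to(-)^t$ to the sequence defining $Y$. The class of $x_M\wedge x_M$ in $\pi_n\Th(M\times M)^{hC}$ maps to $o_0(M)$ in $Y^{hC}\simeq Y_{hC}$, and to $\eps(x_M)$ in $\Th(M\times M)^t\simeq\Th(M)^t$. Hence these two classes have the same boundary in $\pi_{n-1}\Th(M)_{hC}$, up to sign. After truncation, the boundary map from $\pi_n$ of the Tate spectrum is injective.
\end{proof}

\section{Tate spectra of finite pairs}

Let $\cO$ be the localization of $H^*BV$ at the product $e$ of all non-zero linear forms. Put
$$
\cS=\F\otimes_\A\cO,\qquad\Lambda=\pi_{-w}t_VS .
$$

\begin{thm}\label{segal}
The group $\Lambda$ is a finitely generated free $\Z_2$-module, and the Hurewicz map identifies $\Lambda/2$ with the dual of $\cS$. Let $(X,E)$ be a finite pair, with $V$ acting on $X$.
\begin{enumerate}
\item For every integer $c$, the map
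$$
\pi_c\big((X^{hV})^E\big)\otimes\Lambda\to\pi_{c-w}\,t_V\Th_V(X),\qquad\zeta\otimes\omega\mapsto\eps_V(\zeta)\,\omega,
$$
is an isomorphism of finite groups. For $V=C$ this says that $\eps\colon(X^{hC})^E\to\Th(X)^t$ is an equivalence.
\item If $V=C$ and $\kappa\in\Z_2\setminus\Z$, then $(\Th(X)\wedge S^{\kappa(\sigma-1)})^t\simeq0$.
\end{enumerate}
\end{thm}

The proof is algebraic. A map of $\A$-modules is a \emph{Tor-equivalence} if it induces an isomorphism on $\Tor^\A_*(\F,-)$. A module is \emph{acyclic} if these groups vanish.

\subsection*{The Singer construction}
For an $\A$-module $N$ which is bounded below, let $St_V\colon N\to N\hat\otimes\cO$ be the total Steenrod power, normalized to have degree zero. Thus $St_C(y)=\sum t^{-l}Sq^ly$, and $St_V$ is the $w$-fold iterate of $St_C$. Let $R_VN$ be the $\cO$-span of its image. It is an $\A$-submodule, and is free over $\cO$ on the image of a basis of $N$. The functor $R_V$ is exact, preserves sums, and takes $\otimes$ to $\otimes_\cO$. For a bounded below spectrum $T$ of finite type, Steenrod's calculation gives
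$$
H^*((N^VT)_{hV})[e^{-1}]=R_VH^*T .
$$
For $\kappa\in\Z_2$, let $u_\kappa$ be the Thom class of $\kappa(\sigma-1)$, so that $Sq\,u_\kappa=(1+t)^\kappa u_\kappa$.

\begin{lem}\label{singer}
The vector space $\cS$ is finite dimensional and concentrated in degree $-w$, and the projection $R_VN\to N\otimes\cS$ is a Tor-equivalence. If $\kappa\notin\Z$, then $(R_CN)u_\kappa$ is acyclic.
\end{lem}

\begin{proof}
The functor $R_C$ is the Singer construction, which is defined for all $\A$-modules. We quote three facts from \cite[\S\S1--2]{AGM}. First, the residue $R_CN\to\Sigma^{-1}N$ is a Tor-equivalence. Second, $R_C\A$ is free over each of the finite subalgebras $\A(r)$. Third, $R_C^w\F=\cO^U$, where $U\subset GL(V)$ is the stabilizer of a complete flag. Consequently $R_VN=\cO\otimes_{\cO^U}R_C^wN$.

The $2$-group $U$ acts freely on $\operatorname{Spec}\cO$, so $\cO$ is Galois over $\cO^U$. Filter $\cO$ by the annihilators of the powers of the augmentation ideal $J\subset\F[U]$. This filtration is $\A$-stable, with quotients $\cO^U\otimes(J^j/J^{j+1})^*$. So $R_VN$ is an iterated extension of $|U|$ copies of $R_C^wN$. It follows that $\Tor_*(R_V\A)$ is concentrated in $\Tor_0$ and in degree $-w$, with dimension $|U|$. The same description holds for $\cS=\Tor_0(R_V\F)$, because $\Tor_1(R^w_C\F)$ lies in degrees greater than $-w$. The surjection $R_V\A\to R_V\F$ is therefore bijective on $\Tor_0$, and $R_V\A\to\A\otimes\cS$ is a Tor-equivalence. The case of general $N$ follows by taking a free resolution.

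For the last statement we may again take $N=\A$. Over $\A(r)$, the module $(R_C\A)u_\kappa$ is a shift of $R_C\A$, so it is flat over $\A$. It remains to see that all its elements are decomposable. For $j\in\kappa+\Z$, write $[j,y]=t^{j-\kappa}St_C(y)u_\kappa$. Singer's formula reads
$$
Sq^s[j,y]=\sum_l\binom{j-l}{s-2l}\,[j+s-l,Sq^ly].
$$
Since $j\ne-1$, its binary expansion has a lowest zero, say in position $p$. Then $Sq^{2^p}[j-2^p,y]$ is the sum of $[j,y]$ and terms $[j-l,y']$ with $0<l\le2^{p-1}$. Each such $j-l$ has a zero in a position below $p$, so we conclude by induction on $p$.
\end{proof}

\subsection*{Fixed points}
We recall Lannes' functor $\Fix$ \cite[\S4]{Lannes}. It is defined on unstable $\A$-modules with a compatible action of $H^*BV$, and is left adjoint to $H^*BV\otimes-$. It is exact, and $\Fix(H^*BV\otimes L)=T_VL$, where $T_V$ is exact and preserves tensor products. If $X$ is a $2$-finite $V$-space, then $X^{hV}$ is $2$-finite and
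$$
\Fix H^*(X_{hV})\cong H^*(X^{hV})
$$
(see also \cite{Morel}). The unit $L\to H^*BV\otimes\Fix L$ and the projection of Lemma \ref{singer} combine to give a map
\begin{equation}\label{compare}
L\otimes_{H^*BV}R_VN\longrightarrow\Fix L\otimes N\otimes\cS .
\end{equation}

\begin{lem}\label{fix}
The map \eqref{compare} is a Tor-equivalence. If $V=C$ and $\kappa\notin\Z$, its source becomes acyclic when twisted by $u_\kappa$.
\end{lem}

\begin{proof}
Both sides are exact in $L$ and preserve sums. So we may assume $L=H^*BV\otimes F(p)$, where $F(p)=\Gamma^pF(1)=(F(1)^{\otimes p})^{\Sigma_p}$ is the free unstable module. Then $\Fix L=\Gamma^p(F(1)\oplus V)$.

Regard $F(1)\otimes\cO$ as the module of additive polynomials in a variable $y$ over $\cO$. For $p=1$, the unit is the identity together with the evaluation map
$$
F(1)\otimes\cO\to\operatorname{Hom}(V^*,\cO)=V\otimes\cO .
$$
Evaluation is bijective on the polynomials of degree less than $2^w$, since the Moore determinant $e$ is invertible. Its kernel is spanned by the $2^j$-th powers of $\prod_{\chi\in V^*}(y+\chi)=e\,St_V(y)$. We obtain an exact sequence
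$$
0\to R_VF(1)\to F(1)\otimes\cO\to V\otimes\cO\to0 ,
$$
which splits over $\cO$. Filter $F(p)\otimes\cO=\Gamma^p_\cO(F(1)\otimes\cO)$ by the number of factors in $R_VF(1)$, and filter $\Fix L$ by the number of factors in $F(1)$. Then \eqref{compare} is a filtered map, and on the quotients it is the projection
$$
R_V(\Gamma^jF(1)\otimes N)\otimes\Gamma^{p-j}V\to\Gamma^jF(1)\otimes N\otimes\cS\otimes\Gamma^{p-j}V .
$$
Both claims now follow from Lemma \ref{singer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{segal}]
For a tower of bounded below spectra of finite type, there is a natural Adams spectral sequence which begins with $\operatorname{Ext}_\A$ of the colimit of the cohomology groups and converges strongly to the homotopy of the $2$-completed limit \cite[\S2]{LNR}. For $t_VS$ this colimit is $\cO$. By Lemma \ref{singer}, the $E_2$-term is that of a wedge of $(-w)$-spheres indexed by a basis of $\cS^*$. The bottom classes survive for degree reasons, so $t_VS$ is the completion of this wedge. This proves the statement about $\Lambda$.

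We must show that $(X^{hV})^E\wedge t_VS\to t_V\Th_V(X,E)$ is an equivalence. Both sides are exact in $E$, since the cross terms in the smash power of an extension are induced from proper subgroups. The fundamental groups of $X$ are $2$-groups, so $E$ is built from finitely many shifts of local systems which are constant with value $H$ on one component and zero on the others. If that component is not $V$-invariant, both sides vanish. Otherwise we replace $X$ by it, and $\Th_V(X,E)=X_+\wedge N^VH$.

The Tate diagonal of $H$ induces the projection $R_V\A\to\A\otimes\cS$. Indeed, by Lemma \ref{singer} an $\A$-linear map of this form is determined by its composite to $\cS$, and that composite is computed by naturality along $S\to H$. So our map induces \eqref{compare} in cohomology, with $L=H^*(X_{hV})$ and $N=\A$. Lemma \ref{fix} and the spectral sequence give (1). The same reductions give (2).
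\end{proof}

\section{The limit of a sequence of manifolds}\label{limits}

\subsection*{Profinite spaces}
By a \emph{profinite space} we mean a pro-object of $2$-finite spaces. Equivalently, it is a functor from $2$-finite spaces to spaces which preserves finite limits. Its cohomology is the colimit of the cohomology of its terms, and a map of profinite spaces which is a cohomology isomorphism is an equivalence \cite{Morel}. Homotopy fixed points are formed termwise.

Let $bo$ be the connected cover of $ko$. The completion of $BO$ is the tower $\widehat{BO}=\{Q_j\}$, where $Q_j=\Omega^\infty((bo/2^j)_{\le j})$. The smash product of the universal spherical fibration over $BO$ with the $2$-finite spectrum $(S/2^l)_{\le l}$ is pulled back from some $Q_j$. Letting $l$ vary, we see that a profinite space $W$ with a map $\nu\colon W\to\widehat{BO}$ determines a pro-object $(W,\nu)$ of finite pairs. We call its terms the \emph{stages} of $W$.

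The homotopy groups of $W^\nu$, of $t_V\Th_V(W)$, and so on, are defined as inverse limits over the stages. By Theorem \ref{segal} these are limits of finite groups. So exact sequences are preserved, and Theorem \ref{segal} holds for $(W,\nu)$, apart from finiteness.

\subsection*{Ultraproducts}
Let $M_i$ be a sequence of closed manifolds. The functor
$$
B\longmapsto\colim_{I\in\mathfrak u}\ \prod_{i\in I}\Map(M_i,B)
$$
on $2$-finite spaces preserves finite limits, so it defines a profinite space $\hat B$. In each degree, $H^*\hat B$ is the ultraproduct of the groups $H^*M_i$. The same construction with equivariant maps out of $M_i\times M_i$ defines a pro-object $\hat X$ of $2$-finite $C$-spaces, and $H^*(\hat X_{hC})$ is the ultraproduct of the groups $H^*((M_i\times M_i)_{hC})$. In general $\hat X$ differs from $\hat B\times\hat B$.

The diagonals, the first projections and the normal bundles give maps
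$$
\hat B\xrightarrow{\ \Delta\ }\hat X\longrightarrow\hat B\xrightarrow{\ \nu\ }\widehat{BO},
$$
of which $\Delta$ is equivariant. Each stage receives a map of pairs from $M_i$, respectively $M_i\times M_i$, for almost all $i$. Let $\hat Y$ be the cofiber of $\Th(\hat B)\to\Th(\hat X)$, and put
$$
\Phi=\hat B^{hC}=\Map(BC,\hat B).
$$
We write $\ev\colon\Phi\to\hat B$ for evaluation and $\operatorname{con}\colon\hat B\to\Phi$ for the inclusion of constant maps.

\begin{lem}\label{square}
The composite $\hat X^{hC}\to\hat X\to\hat B$ is an equivalence.
\end{lem}

\begin{proof}
For any space $W$, the transfers in $H^*((W\times W)_{hC})$ are killed by $t$. The quotient by them is $\F[t]\otimes H^*W$, with the degrees in $H^*W$ doubled. In each degree this quotient commutes with ultraproducts. So the kernel and cokernel of
$$
H^*((\hat B\times\hat B)_{hC})\to H^*(\hat X_{hC})
$$
are killed by $t$. By adjunction, $\Fix$ vanishes on such modules. Hence $\hat X^{hC}\to(\hat B\times\hat B)^{hC}=\hat B$ is a cohomology isomorphism.
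\end{proof}

\begin{cor}\label{arcs}
The maps $\Delta^{hC}$ and $\Delta^{hC}\circ\operatorname{con}\circ\ev$ from $\Phi$ to $\hat X^{hC}$ are homotopic as maps of pairs. The map $\pi_*\Th(\hat B)^t\to\pi_*\Th(\hat X)^t$ is identified by $\eps$ with the split surjection $\ev\colon\pi_*\Phi^\nu\to\pi_*\hat B^\nu$.
\end{cor}

\begin{proof}
Both maps become $\ev$ when composed with the equivalence of Lemma \ref{square}. The second statement then follows from Theorem \ref{segal}.
\end{proof}

\subsection*{The limiting obstruction}
From now on fix $q\ge2$, and assume that
\begin{equation}\label{bad}
n_i=\dim M_i\to\infty,\qquad o_{n_i-q}(M_i)\ne0\quad\text{for all } i.
\end{equation}
Let $\kappa=\lim_in_i\in\Z_2$ and $\Theta=S^{\kappa(\sigma-1)}$. Choose $D_i<n_i$, with $\lim_iD_i=\infty$, so that every $2$-adic multiple of $(n_i-\kappa)(\sigma-1)$ is trivial over $\R P^{D_i+1}$. Periodicity gives maps $S^{n_i(\sigma-1)}\to\Theta_{\le D_i}$. They transport $\ell(M_i)$ to classes
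$$
\ell_i\in\pi_1(Y(M_i)_{\le D_i}\wedge\Theta)^t .
$$
Taking the limit at each stage, we get
$$
\ell=\lim\nolimits_i\ell_i\in\pi_1(\hat Y\wedge\Theta)^t .
$$

We must check that the obstruction is not lost in the limit. This needs some care, since the classes $o_{n_i-q}(M_i)$ may become more and more divisible by $2$. Let $I$ be the Brown--Comenetz dual of the sphere, with $\pi_0I=\Z/2^\infty$. Let $K$ be the connective cover of $\Theta^{-1}\wedge S^{q\sigma}\wedge I$. Its homotopy lies in degrees $0,\dots,q$. We have $\pi_qK=\Z/2^\infty$, and the other groups are finite. So $K/2^r$ is $2$-finite, with top homotopy group
$$
\pi_{q+1}(K/2^r)=\{a\in\Z/2^\infty:2^ra=0\}.
$$
On these groups, the projection $K/2^{r+s}\to K/2^r$ is multiplication by $2^s$.

\begin{prop}\label{detect}
Let $r=q+1$. For every $s\ge0$ there is a $C$-map $y\colon\hat Y\to K/2^{r+s}$ such that the image of $y(\ell)$ in $\pi_1(K/2^r\wedge\Theta)^t$ is non-zero.
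\end{prop}

\begin{proof}
By periodicity, $o_{n_i-q}(M_i)$ may be regarded as an element of
$$
\pi_0(Y(M_i)\wedge\Theta\wedge S^{-q\sigma})_{hC},
$$
where it is the boundary of $\ell_i$. By Proposition \ref{haefliger}, some homomorphism from this group to $\Z/2^\infty$ is non-zero on it. Such a homomorphism is the same as a $C$-map $y_i\colon Y(M_i)\to K$, and $y_i(\ell_i)\in\pi_1(K\wedge\Theta)^t$ is non-zero. This group is killed by $2^{q+1}$, so it injects into $\pi_1(K/2^r\wedge\Theta)^t$.

For a $2$-finite $C$-spectrum $K'$, consider the natural map from $[\hat Y,K']^C$ to the ultraproduct of the groups $[Y(M_i),K']^C$. It is bijective when $K'$ is a shift of $H$, by the Thom isomorphism. By the five lemma it is bijective for all $K'$. Let $y$ correspond to the reductions of the $y_i$ mod $2^{r+s}$. Then $y(\ell)=y_i(\ell_i)$ for almost all $i$.
\end{proof}

\begin{cor}\label{integer}
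The limit $\kappa$ is a non-negative integer.
\end{cor}

\begin{proof}
We have $\ell\ne0$, so $\kappa\in\Z$ by Theorem \ref{segal}(2). Then $\ell\in\pi_{\kappa+1}\hat Y^t$. By Corollary \ref{arcs} this group injects into $\pi_\kappa\Phi^\nu$, which vanishes for $\kappa<0$.
\end{proof}

We now write $c=\kappa$ and $m_i=n_i-c$. For almost all $i$, the number $m_i$ is positive and divisible by any given power of $2$. Let $\beta_i=\beta^{m_i}$ be the periodicity class, chosen so that $\ell_i=\beta_i^{-1}\ell(M_i)$. By Theorem \ref{segal} there is a unique $\zeta\in\pi_c\Phi^\nu$ with
\begin{equation}\label{zeta}
\eps(\zeta)=\lim\nolimits_i\beta_i^{-1}\eps(x_{M_i})\in\pi_c\Th(\hat B)^t .
\end{equation}
By Lemma \ref{boundary} and Corollary \ref{arcs},
\begin{equation}\label{dl}
\partial\ell=\pm\eps(\zeta),\qquad\ev(\zeta)=0 .
\end{equation}

\section{Norms}

Suppose that $\alpha(m_i)\ge w\geq 1$ for almost all $i$, and let $V$ have rank $w$. Put $\Phi_V=\Map(BV,\hat B)$. An element $v\in V$ is a homomorphism $C\to V$, and gives a restriction map $r_v\colon\Phi_V\to\Phi$.

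\begin{thm}\label{norms}
There are a class $\zeta_V\in\pi_c\Phi_V^\nu$ and $2$-adic integers $g_v$, for $v\in V$, such that
$$
r_v(\zeta_V)=g_v\,\zeta\quad\text{for all }v,\qquad\text{and}\qquad\sum_vg_v\ \text{ is odd}.
$$
\end{thm}

The hypothesis on $\alpha(m_i)$ enters through the next lemma. Let $z_0=0$, and for $v\ne0$ let
$$
z_v=\prod_{\chi\ne0,\ \chi(v)=0}\chi\ \Big/\prod_{\chi(v)=1}\chi\quad\in\cO .
$$

\begin{lem}\label{carlitz}
If $\alpha(m)\ge w$, then $\sum_{v\in V}z_v^m\ne0$.
\end{lem}

\begin{proof}
We have $z_v=P_v^2/e$, where $P_v$ is the Moore determinant of a basis of $v^\perp\subset V^*$. The Moore determinant is multilinear and alternating over $\F$, and $\bigwedge^{w-1}V^*\cong V$. Therefore $z_v$ is additive in $v$.

Let $v_1,\dots,v_w$ be a basis of $V$ with dual basis $t_1,\dots,t_w$, and put $z_j=z_{v_j}$. In the lexicographic order, the leading monomial of $z_j$ is $t_j^{-2^{w-j}}\prod_{l>j}t_l^{2^{w-l}}$. The exponent vectors are linearly independent, so the $z_j$ are algebraically independent.

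By additivity, $\sum_vz_v^m$ is the sum of those monomials of $(z_1+\dots+z_w)^m$ which involve every variable. The monomials of this power correspond bijectively to the ways of distributing the binary digits of $m$ among the $w$ variables. When $\alpha(m)\ge w$, some distribution uses them all.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norms}]
Expand the elements of $\cO$ as iterated Laurent series in $t_1,\dots,t_w$. The coefficient of $(t_1\cdots t_w)^{-1}$ vanishes on $\A$-decomposable elements. By Theorem \ref{segal}, this functional is the Hurewicz image of some $\omega\in\Lambda$.

The element $s_i=\sum_vz_v^{m_i}$ is non-zero by Lemma \ref{carlitz}. Let $h_i$ be the inverse of a monomial occurring in its expansion. The exponents of $h_i$ are divisible by the largest power of $2$ dividing $m_i$. So $h_i$ lifts to $\pi_{-m_i}(S_{\le D_i})^{\tau V}$, as a product of periodicity classes pulled back along the characters $t_j$. Put
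$$
\mu_i=h_i\,\omega\in\pi_{-m_i-w}\,t_V(S_{\le D_i}),
$$
and define
\begin{equation}\label{xi}
\xi=\lim\nolimits_i\ \eps_V(x_{M_i})\,\mu_i\ \in\ \pi_{c-w}\,t_V\Th_V(\hat B)\cong\pi_c\Phi_V^\nu\otimes\Lambda .
\end{equation}

Let $v\ne0$, and let $N_v$ be the norm from $\langle v\rangle$ to $V$. The diagonal $\hat B\to\Map(V/\langle v\rangle,\hat B)$ induces $r_v$ on homotopy fixed points. So under the isomorphism of Theorem \ref{segal}, it takes $\xi$ to $(r_v\otimes1)\xi$. We compute this image in a second way. Fix a stage $(B,E)$ and an integer $D$. By \eqref{zeta}, for almost all $i$ we have
$$
\eps(x_{M_i})=\eps(\zeta)\,\beta_i\quad\text{in }\pi_{n_i}(\Th(B)_{\le D})^t .
$$
Take norms, truncate, and apply Lemma \ref{eps}(1) to both $x_{M_i}$ and $\zeta$. We find that the diagonal takes $\eps_V(x_{M_i})$ to
$$
\pm\,\eps_V(\zeta)\,N_v(\beta_i)\ \in\ \pi_{n_i}\big((N_v\Th(B))_{\le D}\big)^{\tau V},
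$$
where $N_v(\beta_i)$ is regarded as a class in $(S_{\le D_i})^{\tau V}$. The sign does not depend on the stage or on $D$. Multiplying by $\mu_i$ and passing to the limit gives
$$
(r_v\otimes1)\xi=\zeta\otimes\omega_v,\qquad\text{where }\ \omega_v=\lim\nolimits_i\pm N_v(\beta_i)\,\mu_i\in\Lambda .
$$
This also holds for $v=0$ if we set $\omega_0=0$. Indeed, $r_0=\operatorname{con}\circ\ev\circ\, r_v$ for any $v$, and $\ev(\zeta)=0$.

The norm of a Thom class is a Thom class. So the image of $N_v(\beta_i)$ in $\cO$ is the $m_i$-th power of the quotient of the Euler classes of $\Ind1-1$ and $\Ind\sigma$, which is $z_v^{m_i}$. The Hurewicz image of $\sum_v\pm N_v(\beta_i)\mu_i$ is a functional on $\cO$, and its value on $(t_1\cdots t_w)^{-1}$ is therefore the constant term of $s_ih_i$. This is $1$. Hence $\sum_v\omega_v\notin2\Lambda$.

Choose a basis of $\Lambda$, and a coordinate $\lambda\colon\Lambda\to\Z_2$ which is odd on $\sum_v\omega_v$. Then $\zeta_V=(1\otimes\lambda)\xi$ and $g_v=\lambda(\omega_v)$ have the required properties.
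\end{proof}

\section{Finite differences}

A \emph{$V$-family} is a closed $c$-manifold $Z$ together with a splitting $\nu=\bigoplus_{\chi\in V^*}\nu_\chi$ of its normal bundle into virtual bundles. Let $L_\chi$ be the line bundle of $\chi$ over $BV$. The family determines a pair
$$
\tilde Z=Z\times BV,\qquad\tilde\nu=\bigoplus_\chi\nu_\chi\otimes L_\chi .
$$
A \emph{sign change} is an automorphism of $\nu$ which is $\pm1$ on each $\nu_\chi$ and is the identity on $\nu_0$.

\begin{prop}\label{represent}
For each stage $(B,E)$ of $\hat B$ there are a $V$-family $Z$ and a map of pairs $\phi\colon(\tilde Z,\tilde\nu)\to(B,E)$ with the following property. For every sign change $u$, the adjoint of $\phi$ takes $u\,x_Z$ to the image of $\zeta_V$ in $\pi_c\Map(BV,B)^E$.
\end{prop}

\begin{proof}
\emph{Step 1.} Consider a stage $(B',E)$ with a map $B'\to Q_j$ along which $E$ is pulled back. Put $G=\Map(BV,B')$ and $P=\Map(BV,Q_j)$. We claim that the image in $\pi_cG^E$ of any element of $\pi_c\Phi_V^\nu$ is represented by a $V$-family, with a map $\tilde Z\to B'$ lying over the classifying map $\tilde Z\to Q_j$ of $\tilde\nu$.

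The element comes from the profinite space $G\times_P\Map(BV,\widehat{BO})$. By the Atiyah--Segal completion theorem \cite{AS}, the components of $\Map(BV,\widehat{BO})$ form the profinite group $\widetilde{RO}(V)\otimes\Z_2$. The component of $a$ is the translate $a+\hat W$, where $W=\prod_\chi BO$ is mapped in by $(\eta_\chi)\mapsto\sum\eta_\chi\otimes L_\chi$.

The group $\pi_cG^E$ is finite. So the part of our profinite space which lies over a small enough clopen neighborhood of $a$ has the same image in this group as the part lying over $a$. By compactness, the element is a finite sum of classes coming from spaces $G\times_P(a+\hat W)$. Translation in $P$ depends only on the class of $a$ in the finite group $\pi_0P$, so we may assume that $a\in\widetilde{RO}(V)$. Then $G\times_P(a+W)$ is an ordinary space of finite type with the same cohomology as $G\times_P(a+\hat W)$. The two Thom spectra therefore have the same $2$-completed homotopy groups, and the same image in $\pi_cG^E$. The Pontryagin--Thom theorem proves the claim.

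\emph{Step 2.} The finite group $\pi_{c-w}t_V\Th_V(B)$ injects into $\pi_{c-w}t_V(\Th_V(B)_{\le D})$ for some $D$. For $\chi\ne0$ and any virtual bundle $\eta$, let $\iota_\chi$ be the automorphism of $\eta\otimes\rho_V$ which is $-1$ on $\eta\otimes\chi$ and the identity on the other summands. Over $BO$ it induces an automorphism of the local system $(\bigwedge_VE)_{\le D}$. This local system has $2$-finite fibers, so the $\iota_\chi$ are defined over some $Q_j$. Choose a stage $(B',E)$ which maps to $(B,E)$ and to this $Q_j$. Then the $\iota_\chi$ act on $\Th_V(B')_{\le D}$.

By Lemma \ref{eps}(2), each $\iota_\chi$ fixes $\eps_V(x_{M_i})$. By \eqref{xi}, it fixes the image of $\xi$. Write $\xi=\sum_b\xi_b\otimes b$ in terms of the chosen basis of $\Lambda$, and represent each $\xi_b$ by a family $Z_b$ as in Step 1. Pulled back to $Z_b$, the automorphism $\iota_\chi$ acts on the $V$-bundle $\bigoplus_\psi\nu_\psi\otimes\psi\otimes\rho_V$, and is $-1$ exactly on $\bigoplus_\psi\nu_\psi\otimes\psi\otimes\chi$. On the fixed subbundle, it is the sign change which is $-1$ on $\nu_\chi$ alone. These generate all sign changes. So by Lemma \ref{eps}(2) again,
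$$
\sum_b\eps_V(u\,x_{Z_b})\,b=\xi\quad\text{in }\pi_{c-w}t_V(\Th_V(B')_{\le D})
$$
for every sign change $u$. Map this equation to $B$. By the choice of $D$ and Theorem \ref{segal}, the class $u\,x_{Z_b}$ maps to $\xi_b$ for every $b$. One of the $\xi_b$ is $\zeta_V$.
\end{proof}

Give $\tilde Z$ the trivial $C$-action. For $v\in V$, translation by $Bv\colon BC\to BV$ makes the identity of $\tilde Z$ into an equivariant self-map $\tau_v$, and $\tau_v\tau_{v'}\simeq\tau_{v+v'}$. We also write $\tau_v$ for the induced self-map of $\Th(\tilde Z)$. The restriction of $\phi\tau_v$ to $Z\subset\tilde Z$ corresponds to the composite of $r_v$ with the adjoint of $\phi$. So, in the situation of Proposition \ref{represent}, Theorem \ref{norms} gives
\begin{equation}\label{vertex}
\phi\,\tau_v\,\eps(u\,x_Z)=g_v\,\eps(\zeta)\quad\text{in }\pi_c\Th(B)^t .
\end{equation}
Fix a basis $v_1,\dots,v_w$ of $V$, and let $V'$ be the span of $v_2,\dots,v_w$.

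\begin{prop}\label{difference}
Let $Z$ be a $V$-family and $d=\alpha(c)+w-1$. For suitable signs and sign changes $u_v$, the class
$$
\sum_{v\in V'}\pm\,\tau_v\,\eps(u_vx_Z)\in\pi_c\Th(\tilde Z)^t
$$
is represented by a $C$-map $f\colon S^{c+(d-c)\sigma}\to\Th(\tilde Z)$. If $w\ge2$ or $\alpha(c)\ge2$, the underlying class of $f$ is killed, $2$-locally, by a power $2^s$ depending only on $c$ and $w$.
\end{prop}

\begin{proof}
The element $v$ acts on $\tilde\nu$, by $(-1)^{\chi(v)}$ on the summand indexed by $\chi$. For a line $L\subset\rho=\R^2$, let $\gamma_{v,L}$ be the automorphism of $\tilde\nu\otimes\rho$ which is $v$ on $\tilde\nu\otimes L$ and the identity on $\tilde\nu\otimes L^\perp$. The underlying map of $\tau_v$ applies the monodromy along the loop $v$ to one of the two smash factors. It is therefore induced by $\gamma_{v,L}$ for a coordinate axis $L$. When $L$ is the fixed line, $\gamma_{v,L}$ is equivariant, and we call it $\gamma_v$.

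Rotating $L$ gives a null homotopy of the underlying map of $\tau_v-\gamma_v$. By the cofiber sequence $C_+\to S^0\to S^\sigma$, the map $\tau_v-\gamma_v$ extends to a $C$-map
$$
\delta_v\colon S^\sigma\wedge\Th(\tilde Z)\to\Th(\tilde Z),
$$
which is fiberwise over $Z$. Define $f=\delta_{v_2}\cdots\delta_{v_w}f_Z$, with $f_Z$ as in Proposition \ref{cohen}. It represents
$$
(\tau_{v_2}-\gamma_{v_2})\cdots(\tau_{v_w}-\gamma_{v_w})\,\eps(x_Z).
$$
The map $\tau_v$ interchanges the summands $\nu_\chi\otimes L_\chi\otimes1$ and $\nu_\chi\otimes L_\chi\otimes\sigma$ when $\chi(v)=1$, and preserves them otherwise. So on expanding the product and moving the $\tau$'s to the left, we obtain one term $\pm\tau_v\gamma\,\eps(x_Z)$ for each $v\in V'$. Here $\gamma$ acts by signs on these summands, and trivially when $\chi=0$. By Lemma \ref{eps}(2), $\gamma\,\eps(x_Z)=\eps(u_vx_Z)$ for a sign change $u_v$.

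If $\alpha(c)\ge2$, the last claim follows from Proposition \ref{cohen}. If $w\ge2$, consider the underlying map of $\delta_{v_w}$ restricted to $\Th(Z)$. It is a family over $Z$ of maps from a $1$-sphere to the Thom spectrum of an orientable virtual bundle of rank zero over $BV$. The homotopy groups of this Thom spectrum in degrees $1,\dots,c+1$ have exponent bounded in terms of $c$ and $w$. By obstruction theory, the order of the family is bounded in the same way.
\end{proof}

\section{Proof of Theorem \ref{main}}

Products of projective spaces show that the condition $\alpha(n)>q$ is necessary. For sufficiency we may assume $q\ge2$, by Remark (1). Suppose that the theorem fails. Then there are closed manifolds $M_i$ of dimensions $n_i\to\infty$, with $\alpha(n_i)>q$, such that $M_i$ does not embed in $\R^{2n_i-q}$. After discarding finitely many of them, \eqref{bad} holds by Proposition \ref{haefliger}.

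We use the notation of \S\ref{limits}. By Corollary \ref{integer}, $c=\lim_in_i$ is a non-negative integer. For almost all $i$ we have $m_i>0$ and $\alpha(n_i)=\alpha(c)+\alpha(m_i)$. So $\alpha(m_i)\ge w$, where
$$
w=\max(1,\ q+1-\alpha(c)).
$$
Put $d=\alpha(c)+w-1$. Then $d\ge q$. Moreover $w\ge2$ or $\alpha(c)\ge2$, because $q\ge2$. Let $s$ be the exponent given by Proposition \ref{difference}, and let $y$ be the map given by Proposition \ref{detect} for this $s$.

We make three successive choices.
\begin{itemize}
\item Choose a stage $Y_0$ of $\hat Y$ on which $y$ is defined.
\item Choose a later stage $\Th(B_1)\to\Th(X_1)\to Y_1$ for which the map $\pi_{c+1}\Th(X_1)^t\to\pi_{c+1}Y_0^t$ is zero. This is possible because the groups are finite, and the map is zero in the limit by Corollary \ref{arcs}.
\item Choose a stage $(B,E)$ of $\hat B$, later than $B_1$, on which the homotopy of Corollary \ref{arcs} between the two maps $B^{hC}\to X_1^{hC}$ is defined.
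\end{itemize}
Apply Proposition \ref{represent} to $(B,E)$ to obtain $\phi\colon\tilde Z\to B$, and let $f$ be as in Proposition \ref{difference}.

The equivariant maps $\phi\tau_{v_1}$ and $\phi$ correspond to maps $\tilde Z\to B^{hC}$, and the second is obtained from the first by applying $\operatorname{con}\circ\ev$. By the third choice, they become equivariantly homotopic in $X_1$, as maps of pairs. So the $C$-map
$$
\phi(\tau_{v_1}-1)\colon\Th(\tilde Z)\to\Th(B_1)
$$
becomes null in $\Th(X_1)$, and its suspension lifts to a map $\psi\colon\Sigma\Th(\tilde Z)\to Y_1$. Let $\ell'\in\pi_{c+1}Y_1^t$ be the class of
$$
\psi\circ\Sigma f\colon S^{c+1+(d-c)\sigma}\to Y_1 .
$$
By \eqref{vertex} and \eqref{dl},
$$
\partial\ell'=\Big(\sum_{v\in V}\pm g_v\Big)\eps(\zeta)=g\,\partial\ell ,
$$
where $g\in\Z_2$ is odd by Theorem \ref{norms}. Thus $\ell'-g\ell$ comes from $\pi_{c+1}\Th(X_1)^t$. By the second choice, $\ell'=g\ell$ in $\pi_{c+1}Y_0^t$.

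Finally, consider the composite
$$
S^{c+1+(d-c)\sigma}\xrightarrow{\ \psi\circ\Sigma f\ }Y_0\xrightarrow{\ y\ }K/2^{r+s}\longrightarrow K/2^r .
$$
Its source is a sphere of dimension $d+1\ge q+1$, and its target has no homotopy above degree $q+1$. An equivariant map of this kind is determined by its underlying homotopy class. If $d>q$, that class is zero. If $d=q$, the underlying class in $\pi_{q+1}(K/2^{r+s})$ is killed by $2^s$, so its image in $\pi_{q+1}(K/2^r)$ is again zero.

It follows that $g\,y(\ell)$, and hence $y(\ell)$, vanishes in the Tate spectrum of $K/2^r$. This contradicts Proposition \ref{detect}, and Theorem \ref{main} is proved. \qed

\end{document}
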